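\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newcommand{\R}{\mathbf R}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\m}{\mathfrak m}
\newcommand{\A}{\mathbf A}

\title{$L^p$ Estimates for Maximal Averages Along Lipschitz Vector Fields in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $v=(1,u)$ be a planar vector field that is Lipschitz in the second variable. Consider the short rectangles of a fixed width that are aligned with $v$ on a fraction $\delta$ of their area. We show that the associated maximal operator is bounded on $L^p$ for every $p>1$, with norm at most $C_p\delta^{-N_p}$, uniformly in the field and the width. This proves the fixed-width conjecture of Lacey and Li, which asked for such a bound at a single $p<2$. Bateman had proved it for fields depending on one variable.
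\end{abstract}

\section{Introduction}

In their work on the Hilbert transform along a vector field, Lacey and Li \cite{LL1,LL2} introduced a Kakeya maximal operator adapted to the field. They proved a weak $L^2$ estimate for it, and conjectured that an estimate holds below $L^2$. We prove their conjecture for rectangles of a fixed width, which is the form that their argument requires.

Let $v=(1,u)$, where $u\colon\R^2\to[-1,1]$ is measurable. Let $\|v\|_{lip}$ be any positive number such that
\[
|u(x,y)-u(x,y')|\le\|v\|_{lip}\,|y-y'|.
\]
No regularity in $x$ is assumed. For a rectangle $R$ of length $L(R)$ and width $W(R)\le L(R)$, let $EX(R)$ be the interval of length $W(R)/L(R)$ centered at the slope of $R$, and let $V(R)=\{z\in R: u(z)\in EX(R)\}$. For $0<\delta\le1$ and $w>0$, put
\[
\mathcal R_{\delta,w,v}=\Big\{R:\ L(R)\le\frac1{100\|v\|_{lip}},\ \ w\le W(R)\le 2w,\ \ |V(R)|\ge\delta|R|\Big\},
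\]
\[
M_{\delta,w,v}f(z)=\sup_{z\in R\in\mathcal R_{\delta,w,v}}\frac1{|R|}\int_R|f|.
\]

Lacey and Li showed that this operator is of weak type $(2,2)$ with norm $O(\delta^{-1/2})$ when $v$ is Lipschitz; see \cite{BT,DGTZ} for simpler proofs. They conjectured a weak type $(p,p)$ bound $O(\delta^{-N})$ for some $p<2$ and some $N$. They verified it under a condition of Bourgain that includes real analytic fields. The closest earlier result to ours is the following.

\begin{thm}[Bateman \cite{B1}]
If $u$ depends only on $x$, then $\|M_{\delta,w,v}\|_{L^p\to L^p}\lesssim_p\delta^{-1}$ for $p>1$.
\end{thm}

In \cite{B2} the bound for $p<2$ is improved to $\delta^{1-2/p}$ times a logarithm, and this power is sharp. Guo \cite{G} carried related covering lemmas over to fields that are constant on Lipschitz curves. For general Lipschitz fields the conjecture has remained open; see \cite{DP,Z}. We remove the one-variable hypothesis.

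\begin{thm}\label{main}
For every $p>1$ there are $C_p$ and $N_p$ such that
\[
\|M_{\delta,w,v}\|_{L^p\to L^p}\le C_p\,\delta^{-N_p}
\]
for all $\delta$, $w$ and $v$ as above.
\end{thm}

Fields of unit length, as in \cite{LL1}, are treated by sorting the rectangles into finitely many narrow sectors and rotating; only numerical constants change. Thus the hypothesis of the conditional theorem of \cite{LL1} on the Hilbert transform holds for every Lipschitz field. We claim nothing new about that operator, since its $L^2$ boundedness for Lipschitz fields has recently been obtained in \cite{O}.

Two questions remain. First, we do not find the best exponent $N_p$, and ours is very large near $p=1$. (For Lipschitz $v$, interpolation with the weak $L^2$ bound gives any exponent $N>1/2$ when $p$ is close enough to $2$.) Second, Lacey and Li also made a stronger conjecture, in which all widths are allowed at once. We do not prove it.

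Several ingredients are borrowed. The greedy selections follow C\'ordoba and Fefferman \cite{CF}, and the counting of crossing pairs follows C\'ordoba \cite{C}. The fact that different directions are popular on disjoint sets of abscissas is central in \cite{LL2,B1}. Lemma \ref{flat} is a variant of the flatness estimates of Jones \cite{J}.

In Section \ref{reductions} we reduce Theorem \ref{main} to an estimate for tubes with a narrower interval of uncertainty. In Section \ref{mainproof} we prove that estimate. Throughout, $1<p<2$, $q=p/(p-1)>2$, and implicit constants may depend on $p$.

\section{Reductions}\label{reductions}

\subsection{Tubes}

We identify the line $\ell(x)=c+sx$ with the point $(c,s)$, and put $d(\ell,\ell')=\max(|c-c'|,|s-s'|)$. Averages and densities are written $\av{f}_T$ and $\av{V}_I=|V\cap I|/|I|$. Let $u\colon[0,1]\times\R\to\R$ be measurable and $\varepsilon$-Lipschitz in $y$, with $\varepsilon\le10^{-5}$. Define
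\[
V(\ell,b)=\{x\in[0,1]:|u(x,\ell(x))-s|\le b\}.
\]
The Lipschitz condition gives
\begin{gather}
V(\ell,b)\subseteq V(\ell',b+2d(\ell,\ell')),\label{V1}\\
V(\ell,b)\cap V(\ell',b')\ne\emptyset\ \Longrightarrow\ |s-s'|\le b+b'+2\varepsilon\, d(\ell,\ell').\label{V2}
\end{gather}

For a dyadic interval $I\subseteq[0,1]$ and rational $c,s,b$, define the \emph{tube} $T=T(\ell,b,I)$ and its subset $T^*$ by
\[
T=\{(x,y):x\in I,\ |y-\ell(x)|\le b\},\qquad T^*=\{(x,y)\in T:x\in V(\ell,b)\}.
\]
Let $\mathcal U_\delta$ be the set of tubes with $\av{V(\ell,b)}_I\ge\delta$, and let
\[
U_\delta f(z)=\sup\{\av{|f|}_T:\ T\in\mathcal U_\delta,\ z\in T^*\}.
\]
Let $A_U(\delta)$ be the least $A$ such that $|\{U_\delta\one_E>\lambda\}|\le A\lambda^{-p}|E|$ for all $E$ and $\lambda$.

\begin{thm}\label{narrow}
There is $N=N(p)$ such that $A_U(\delta)\lesssim\delta^{-N}$, uniformly in $u$.
\end{thm}

We will use this bound in a dual form. Suppose that the tubes of a family in $\mathcal U_\delta$ have subsets $Y_T\subseteq T^*$ with bounded overlap and $|Y_T|\sim\delta|T|$. Then for every set $X$,
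\begin{equation}\label{dual}
\sum|T\cap X|\lesssim\frac1\delta\int_{\bigcup Y_T}U_\delta\one_X\lesssim\Big(\frac{A_U(\delta)|X|}{\delta}\Big)^{1/p}\Big(\sum|T|\Big)^{1/q}.
\end{equation}

\subsection{From rectangles to parallelograms}

The rest of this section deduces Theorem \ref{main} from Theorem \ref{narrow}. Dilate so that $\|v\|_{lip}=\varepsilon=10^{-8}$. Let $R\in\mathcal R_{\delta,w,v}$ have length $L$ and central line $\ell$. Then $|u(x,\ell(x))-s|\le2w/L$ on the projection of $V(R)$ to the $x$-axis, and this projection has measure $\gtrsim\delta L$.

First consider lengths in a single range $[L,2L]$. If two such rectangles meet and their slopes differ by $\theta>10w/L$, then the projections of their sets $V(R)$ are disjoint. Indeed, a common abscissa would give $\theta\le\theta/25+5w/L$. So from any finite family we can select a subfamily with overlap $O(1/\delta)$ whose fixed dilates cover the family. This gives a weak $(1,1)$ bound $O(1/\delta)$.

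We may therefore assume that all lengths are less than a small constant. Put $\Lambda=128$. By the usual shifted dyadic grids, and after changing $w$ and $\delta$ by constant factors, we may replace the rectangles by parallelograms $P=T(\ell,w,I)$ such that $w$ is a power of $2$, $I\subseteq[0,1]$ is $\Lambda$-adic, and
\[
\av{V(\ell,\theta_I)}_I\ge\delta,\qquad\text{where }\theta_I=w/|I|.
\]

\begin{lemma}\label{reorient}
Let $0<\lambda<1$, and let $\mathcal P$ be a finite family of such parallelograms, each with $|E\cap P|>\lambda|P|$. Then, for some $N=N(p)$,
\[
\Big|\bigcup_{P\in\mathcal P}P\Big|\lesssim\delta^{-N}\lambda^{-p}\log^p(2/\lambda)\,|E|.
\]
\end{lemma}

Since $p\in(1,2)$ is arbitrary, Theorem \ref{main} follows by Marcinkiewicz interpolation with the $L^\infty$ bound.

\subsection{Proof of Lemma \ref{reorient}}

We cut the parallelograms into pieces and turn the pieces slightly, so that they become members of $\mathcal U_{\delta/4}$ for a new field.

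Go through $\mathcal P$ from longest to shortest. Discard $P'$ if it meets a retained $P$ with $|s-s'|\le30\theta_{I'}$. A discarded parallelogram lies in a fixed vertical dilate of a retained one. So it suffices to bound $\sum|P|$ over the retained family, which we again call $\mathcal P$. We use only $\Lambda$-adic intervals, of length at least the minimal length occurring in $\mathcal P$.

A \emph{block} is a pair $B=(\ell_B,I)$ with $\ell_B\in\theta_I\mathbf Z^2$. Write $V_B(r)=V(\ell_B,r\theta_I)$, and call $B$ \emph{popular} if $\av{V_B(3)}_I\ge\delta/2$. Let $\operatorname{var}_I(V)$ be the mean of $(\av V_{I'}-\av V_I)^2$ over the children $I'$ of $I$. Give a popular block the weight
\[
\pi(B)=\operatorname{var}_I(V_B(10))+\av{V_B(\Lambda^2)\setminus V_B(10)}_I,
\]
except that $\pi(B)=1$ if $I$ has minimal length. Other blocks have weight $0$.

Fix $P=T(\ell,w,I_0)\in\mathcal P$ and $x\in I_0$. Let $I_0\supset I_1\supset\cdots$ be the intervals containing $x$, and let $B_j$ be the block over $I_j$ whose line is nearest to $\ell$. Define the martingale
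\[
X_j=\sum_{i<j}\big(\av{V_{B_i}(10)}_{I_{i+1}}-\av{V_{B_i}(10)}_{I_i}\big).
\]
By \eqref{V1}, $V(\ell,\theta_{I_0})\subseteq V_{B_0}(3)$ and $V_{B_j}(10)\subseteq V_{B_{j+1}}(3)$. Hence $\av{V_{B_j}(3)}_{I_j}\ge\delta+X_j$ by induction.

Put $\kappa=\delta^2/(8\Lambda\log(2/\lambda))$. Say that $P$ \emph{uses} $B_j$ if $X_i>-\delta/2$ for all $i\le j$ and $\sum_{i<j}\pi(B_i)<\kappa$. This depends only on $P$ and $I_j$, and used blocks are popular. Along any $x$, the blocks used by $P$ have total weight at most $3$.

If this total weight is less than $\kappa$, then $X_j$ has reached $-\delta/2$ with $\sum_{i<j}\pi(B_i)<\kappa$. The $i$th increment of $X$ is at most $(\Lambda\pi(B_i))^{1/2}$ in size. By the Azuma--Hoeffding inequality, such $x$ make up a fraction at most $e^{-\delta^2/(8\Lambda\kappa)}=\lambda/2$ of $I_0$.

For $B=(\ell_B,I)$, let $S_B$ be the union of the \emph{pieces} $P\cap(I\times\R)$ over all $P$ that use $B$.

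\begin{claim}
The pieces of a block are pairwise disjoint.
\end{claim}

\begin{proof}
Suppose the pieces of $P$ and $P'$ meet over $x\in I$. Let $I_j\ni x$ be the smallest interval with $|s-s'|>30\theta_{I_j}$, and put $\theta=\theta_{I_j}$. By the selection, both parallelograms lie over all of $I_j$. Also $I_j\supsetneq I$, since $|s-s'|\le\theta_I$. So $P$ and $P'$ use blocks $B_j$ and $B_j'$ over $I_j$.

The slopes of these blocks differ by more than $29\theta$, and their lines are at distance at most $33\Lambda\theta$. By \eqref{V1} and \eqref{V2}, $V_{B_j'}(3)\subseteq V_{B_j}(\Lambda^2)\setminus V_{B_j}(10)$. Thus $\pi(B_j)\ge\delta/2\ge\kappa$, and $P$ uses no later block. This is a contradiction.
\end{proof}

It follows that
\begin{equation}\label{pieces}
\kappa\lambda\sum|P|\le2\sum_B\pi(B)|E\cap S_B|,\qquad\sum_B\pi(B)|S_B|\le3\sum|P|.
\end{equation}

Put $K_0=10^7$. Say that $B'=(\ell',I')$ \emph{obstructs} $B=(\ell,I)$ if $B'\ne B$, $I'\subseteq I$ and $d(\ell,\ell')\le K_0\theta_{I'}$.

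\begin{claim}\label{carleson}
The blocks $B'$ that obstruct $B$ satisfy $\sum\pi(B')|I'|\lesssim|I|/\delta$.
\end{claim}

\begin{proof}
There are $O(1)$ such blocks over each $I'$, so we may ignore those of minimal length. Put $C_{I'}=V(\ell,\theta_{I'})$ and $D_{I'}=V(\ell,(\Lambda^2+2K_0)\theta_{I'})\setminus C_{I'}$. These sets depend only on $|I'|$. The sets $D_{I'}$ at different scales have bounded overlap, and $\av{C_{I'}}_{I'}$ is a submartingale with values in $[0,1]$. Therefore
\[
\sum_{I'\subseteq I}\big(\operatorname{var}_{I'}(C_{I'})+\av{D_{I'}}_{I'}\big)|I'|\lesssim|I|.
\]

Let $B'$ be popular. If $V_{B'}(3)$ misses $C_{I'}$, then $\av{D_{I'}}_{I'}\ge\delta/2$. Otherwise $|s-s'|\le5\theta_{I'}$ by \eqref{V2}, and so
\[
C_{I'}\subseteq V_{B'}(10)\subseteq V_{B'}(\Lambda^2)\subseteq C_{I'}\cup D_{I'}.
\]
In both cases $\pi(B')\lesssim\operatorname{var}_{I'}(C_{I'})+\delta^{-1}\av{D_{I'}}_{I'}$.
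\end{proof}

Now choose each used block independently with probability $c_0\delta^2\pi(B)$, where $c_0$ is a small constant. A chosen block $B=(\ell_B,I)$ \emph{survives} if the intervals of the chosen blocks obstructing it have total length at most $\delta|I|/4$. By Claim \ref{carleson}, a chosen block survives with probability at least $1/2$. For a surviving $B$, let $\widetilde V_B$ be $V_B(3)\cap I$ with those intervals removed. Then $|\widetilde V_B|\ge\delta|I|/4$.

Suppose $x\in\widetilde V_B\cap\widetilde V_{B'}$ with $B\ne B'$ and $I'\subseteq I$. Then $d=d(\ell_B,\ell_{B'})>K_0\theta_{I'}$, and \eqref{V2} gives $|s_B-s_{B'}|\le(6/K_0+2\varepsilon)d$. In particular $|\ell_B(x)-\ell_{B'}(x)|\ge d/2$. We may therefore define
\[
\tilde u(x,y)=s_B\qquad\text{for }x\in\widetilde V_B,\ \ |y-\ell_B(x)|\le10\theta_I.
\]
This function is $10^{-5}$-Lipschitz in $y$, and we extend it with the same constant.

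Each piece of a surviving block $B$ lies in a tube $T(\ell^\sharp,2w,I)$, where $\ell^\sharp$ has slope $s_B$ and is within $\theta_I$ of $\ell_B$. For the field $\tilde u$ we have $V(\ell^\sharp,2w)\supseteq\widetilde V_B$, so this tube belongs to $\mathcal U_{\delta/4}$. The parts of these tubes that lie over the sets $\widetilde V_B$ have bounded overlap. By \eqref{dual} and Theorem \ref{narrow},
\[
\sum_{B\text{ surviving}}|E\cap S_B|\lesssim\delta^{-N}|E|^{1/p}\Big(\sum_{B\text{ surviving}}|S_B|\Big)^{1/q}.
\]
Taking expectations and using \eqref{pieces} gives $\delta^2\kappa\lambda\sum|P|\lesssim\delta^{-N}|E|^{1/p}(\sum|P|)^{1/q}$. This proves the lemma. \qed

\section{Proof of main theorem}\label{mainproof}

It remains to prove Theorem \ref{narrow}. We introduce a slightly larger class of tubes, and state a covering lemma that relates the two classes. We then deduce the theorem from the lemma.

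\subsection{Notation}

By monotone convergence we may consider only tubes with $|I|\ge2^{-M}$, provided our bounds do not depend on $M$.

Let $\mathcal W_\delta$ consist of the tubes $T(\ell,b,I)$ for which there is a dyadic $H\supseteq I$, called a \emph{handle}, such that
\[
\av{V(\ell,b)}_H\ge\delta,\qquad\av{V(\ell,b)}_{I'}\ge\delta/2\quad\text{for all dyadic }I\subseteq I'\subseteq H.
\]
A tube in $\mathcal U_\delta$ belongs to $\mathcal W_\delta$, and we take $H=I$ for it. Define $W_\delta$ and $A_W(\delta)$ from $\mathcal W_\delta$ as before. The analogue of \eqref{dual} holds.

Let $M_V$ be the uncentered maximal operator in $y$. Let $\ell_z$ be the line through $z$ with slope $u(z)$. If $z\in T(\ell,b,I)^*$, then $d(\ell_z,\ell)\le3b$. For fixed $x$ and $x'$, the map $y\mapsto\ell_{(x,y)}(x')$ is bi-Lipschitz. Since
\[
W_\delta f(z)\lesssim2^M\int_0^1M_Vf(x',\ell_z(x'))\,dx',
\]
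the constants $A_U(\delta)$ and $A_W(\delta)$ are finite.

Fix $r$ with $1/p<r<1$. Given $E$, put $g=(M_V\one_E)^r$. Then $\|g\|_{L^{p,1}}\lesssim|E|^{1/p}$, so
\begin{equation}\label{g}
|\{U_\delta g>\lambda\}|\lesssim A_U(\delta)\lambda^{-p}|E|,\qquad|\{W_\delta g>\lambda\}|\lesssim A_W(\delta)\lambda^{-p}|E|.
\end{equation}

\subsection{Statement of Covering Lemma}

\begin{lemma}\label{covering}
Given $K\ge1$ and $\epsilon'>0$, there are $\eta\in(0,1)$ and $C$, depending only on $p,K,\epsilon'$, such that each of the sets
\begin{align*}
G_W&=\{W_\delta\one_E>\lambda,\ \ W_\delta g\le K\lambda,\ \ U_\delta g\le\eta\lambda\},\\
G_U&=\{U_\delta\one_E>\lambda,\ \ U_\delta g\le K\lambda,\ \ U_{(1+\eta)\delta}\,g\le\eta\lambda\}
\end{align*}
has measure at most $(\epsilon'A_W(\delta)+C)\lambda^{-p}|E|$.
\end{lemma}

Let us deduce Theorem \ref{narrow}. Fix $K$ so large that \eqref{g}, applied at height $K\lambda$, gives the bounds $\frac14A_U(\delta)\lambda^{-p}|E|$ and $\frac14A_W(\delta)\lambda^{-p}|E|$. The estimate for $G_W$ with $\epsilon'=1/4$ then gives $A_W(\delta)\le\frac12A_W(\delta)+C(A_U(\delta)+1)$. Hence
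\[
A_W(\delta)\le C_1(A_U(\delta)+1).
\]
Next use the estimate for $G_U$ with $\epsilon'=1/(4C_1)$. It gives
\[
A_U(\delta)\le C_2\big(A_U((1+\eta)\delta)+1\big),
\]
where $C_2$ and $\eta$ depend only on $p$. Since $A_U(\delta)=0$ for $\delta>1$, we may iterate $O(\eta^{-1}\log(2/\delta))$ times to obtain Theorem \ref{narrow}.

\subsection{Proof of Covering Lemma}

Here is the idea. On a vertical line, we group the tubes into sheets of nearly parallel tubes. Near a point of $E$, the hypotheses prevent sheets from merging while the density of $E$ drops by a large factor. So the sheets must concentrate at the same scales as $E$ does. An orthogonality estimate lets us treat these scales one at a time. At one scale we thicken the sheets to tubes of $\mathcal W_\delta$, and we gain because two sparse sheets that cross have a very small intersection.

Implicit constants may now depend on $K$. They do not depend on the small parameter $\alpha$ below.

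\subsubsection{Selection Procedure}

Let $G$ be $G_W$ or $G_U$. Put $(\delta_0,\delta_1)=(\delta/2,\delta)$ in the first case and $(\delta_0,\delta_1)=(\delta,(1+\eta)\delta)$ in the second. In both cases,
\begin{equation}\label{onG}
U_{\delta_1}g\le\eta\lambda\quad\text{and}\quad\frac{\delta_1-\delta_0}{\delta}\,U_\delta g\lesssim\eta\lambda\qquad\text{on }G.
\end{equation}

Up to a set of arbitrarily small measure, $G$ is covered by finitely many sets $R^*$. Here $R=T(\ell_R,b_R,I_R)$ belongs to $\mathcal W_\delta$ or $\mathcal U_\delta$ respectively, $\av{\one_E}_R>\lambda$, and $R^*$ contains a point $z_R\in G$. In particular $\av g_R\le K\lambda$.

Write $V_R=V(\ell_R,b_R)$. Then $\delta_0\le\av{V_R}_{I_R}<\delta_1$, where the second inequality follows from \eqref{onG}. Let $h_R\in[b_R,\infty]$ be the supremum of the numbers $h=2^jb_R$ for which $\av{V(\ell_R,h)}_{I_R}<\delta_1$. Put $K_R=[c_R-b_R,c_R+b_R]$.

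Go through the tubes from longest to shortest. Discard $R'$ if half of $K_{R'}$ is covered by the intervals $K_R$ of previously selected tubes $R$ with
\[
I_{R'}\subseteq I_R\quad\text{and}\quad V_{R'}\subseteq V(\ell_R,h_R).
\]
Otherwise select $R'$. Let $\mathcal G$ be the selected family, and put
\[
\m=\sum_{R\in\mathcal G}b_R|I_R|.
\]

The set $\Omega=\bigcup_{R\in\mathcal G}(V(\ell_R,h_R)\cap I_R)\times K_R$ has measure $\lesssim\delta\m$. For any of our tubes $R$, selected or not, the map $z=(x,y)\mapsto(x,\ell_z(0))$ sends $R^*$ into $\{M_V\one_\Omega\ge1/6\}$. This map distorts measure by a bounded factor. So $\bigcup R^*$ has measure $\lesssim\delta\m$, and it suffices to prove
\begin{equation}\label{goal}
\delta\m\lesssim(\epsilon'A_W(\delta)+C)\lambda^{-p}|E|.
\end{equation}

\subsubsection{Sheets}

Call $R,R'\in\mathcal G$ \emph{parallel} if
\[
|s_R-s_{R'}|\le10^{-4}|c_R-c_{R'}|+4(b_R+b_{R'}),
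\]
and \emph{transverse} otherwise. Say that $R$ is \emph{alive at $(x,b)$} if
\begin{itemize}
\item $x\in I_R$ and $100b_R\le b\le10^{-4}h_R$;
\item no $R'\in\mathcal G$ with $x\in I_{R'}\subseteq I_R$ and $|s_R-s_{R'}|\le10b$ is transverse to $R$.
\end{itemize}
For fixed $R$ and $x$, the values of $b$ for which $R$ is alive form an interval.

Suppose two tubes are alive at $(x,b)$ and $|\ell_R(x)-\ell_{R'}(x)|\le256b$. Their slopes differ by at most $b/5$ if they are parallel, and by more than $10b$ if they are transverse. So for an interval $J$ with $|J|\le256b$, parallelism is an equivalence relation on the tubes alive at $(x,b)$ with $\ell_R(x)\in J$. We call its classes \emph{sheets}.

Let $\sigma$ be a set of pairwise parallel tubes, alive at $(x,b)$, whose lines are within $1024b$ of each other. Then for every $x'\in[0,1]$ and every interval $J'$,
\begin{equation}\label{packing}
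\sum\{b_R:\ R\in\sigma,\ \ell_R(x')\in J',\ b_R\le|J'|\}\lesssim|J'|.
\end{equation}
Indeed, $V_{R'}\subseteq V(\ell_R,h_R)$ for $R,R'\in\sigma$ by \eqref{V1}. So the selection gives disjoint subsets of the $K_R$, of measure at least $b_R$. By parallelism, the intervals $K_R$ occurring in \eqref{packing} lie in an interval of length $O(|J'|)$.

Fix $x$, a dyadic grid on $\R$, and $\Delta\in\{1,256\}$. A \emph{$\Delta$-node} is a pair $v=(J,\sigma)$, where $J$ is in the grid and $\sigma$ is a sheet in $J$ at $(x,|J|/\Delta)$. Let $\mu_v$ be the measure with a mass $b_R$ at $\ell_R(x)$ for each $R\in\sigma$. Put
\[
m_v=\mu_v(J),\qquad f_v=\frac{m_v}{|J|},\qquad D_v=\frac1{m_v}\sup_{J'\subseteq J}\big|\mu_v(J')-f_v|J'|\big|,
\]
the supremum being over all intervals. By \eqref{packing}, $f_v\lesssim1$. Define $\xi_v$ so that the two halves of $J$ have masses $m_v(1\pm\xi_v)/2$.

A \emph{child} of $v$ is a node $(J',\sigma')$ such that $J'$ is a half of $J$ and $\sigma\cap\sigma'\ne\emptyset$. There is at most one child over each half, and a node has at most one parent. The members of $\sigma'\setminus\sigma$ are \emph{born} at the child. All members of a node with no parent are born there. Members of $\sigma$ that belong to no child \emph{die} at $v$. Each tube is born at most once and dies at most once. The mass of a set of tubes means the sum of their $b_R$.

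For $\gamma>0$, let $\psi_\gamma(f)=f(1+f/\gamma)^{-1/2}$. Then $0\le\psi_\gamma'\le1$ and $-\psi_\gamma''\sim\gamma^{-1}(1+f/\gamma)^{-3/2}$. Consequently
\begin{equation}\label{concave}
\sum_{v'}|J'|\psi_\gamma(f_{v'})\le|J|\psi_\gamma(f_v)\Big(1-c\,\xi_v^2\frac{f_v}{f_v+\gamma}\Big)+\sum_{v'}\operatorname{born}(v'),
\end{equation}
where $v'$ runs over the children of $v$ and $\operatorname{born}(v')$ is the mass born at $v'$.

\subsubsection{Tiles}

We now replace the nodes by objects that do not depend on $x$. Let $Q$ be a dyadic square of side $b$ in the $(c,s)$-plane, with center $\ell_Q$. Call $I$ \emph{$Q$-admissible} if $T(\ell_Q,10^6b,I)\in\mathcal W_\delta$. Let $Z(Q,I)$ be the set of $x$ for which $I$ is the smallest $Q$-admissible interval containing $x$. If this set is not empty, then
\begin{equation}\label{Z}
|Z(Q,I)|\ge|I|/4.
\end{equation}
This is clear if $|I|=2^{-M}$. Otherwise some half $I_1$ of $I$ is not admissible, so $V(\ell_Q,10^6b)$ has density less than $\delta/2$ in $I_1$. Any admissible subinterval of $I_1$ must then have its handle inside $I_1$. These handles cover at most half of $I_1$, and \eqref{Z} follows.

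Let $S(Q,x)$ be the set of tubes alive at $(x,b)$ with $|s_R-s_Q|\le2b$ and $|c_R-c_Q|\le512b$. Its members are pairwise parallel. Every tube $R'$ that enters into its definition, as a possible member or through the second condition for being alive, has $V_{R'}\subseteq V(\ell_Q,10^6b)$. So $I_{R'}$ is $Q$-admissible, and for $x\in Z(Q,I)$ we have $x\in I_{R'}$ if and only if $I\subseteq I_{R'}$. Hence $S(Q,x)$ is the same for all $x\in Z(Q,I)$.

Call $\tau=(Q,I)$ a \emph{tile} if $Z_\tau=Z(Q,I)$ is not empty and this common set $S_\tau$ contains a tube $R_0$ with $\ell_{R_0}\in Q$. For $x\in Z_\tau$, the sheet of $R_0$ at $(x,b)$ in an interval $J$ of length at most $256b$ is $\{R\in S_\tau:\ell_R(x)\in J\}$. Put
\begin{gather*}
T_\tau=T(\ell_Q,10^6b,I),\qquad S_\tau'=\{R\in S_\tau:|c_R-c_Q|\le10b\},\\
\varphi_\tau=\frac1b\sum_{R\in S'_\tau}b_R\lesssim1,\qquad Y_\tau=\bigcup_{R\in S'_\tau}R\cap(I\times\R)\subseteq T_\tau.
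\end{gather*}

Fix two dyadic grids, shifted by a third of the side at each scale. For $x\in Z_\tau$, the interval $[\ell_Q(x)-30b,\ell_Q(x)+30b]$ lies in an interval of length $256b$ from one of them. Let $v(\tau,x)$ be the $256$-node over that interval which contains $R_0$. Define
\[
\beta_\tau^2=\frac1{|Z_\tau|}\int_{Z_\tau}D_{v(\tau,x)}^2\,dx.
\]

To each $1$-node $v=(J,\sigma)$ at $x$ we assign a tile $\tau(v)=(Q,I)$. Here $Q$ is a square of side $|J|$ containing the line of a member of $\sigma$, and $I$ is determined by $x\in Z(Q,I)$. Then $\sigma\subseteq S'_{\tau(v)}$, $f_v\le\varphi_{\tau(v)}$, and $\{x\}\times J\subseteq T_{\tau(v)}$. Distinct nodes over the same $J$ receive distinct tiles.

We need three lemmas. Write $L_\varphi=\log(2+1/\varphi)$, $\A=(A_W(\delta)/\delta)^{1/p}$, and $|\mathcal T|=\sum_{\tau\in\mathcal T}|T_\tau|$.

\begin{lemma}\label{flat}
For $\varphi>0$, we have $\sum_{\tau:\,\varphi_\tau\ge\varphi}\beta_\tau^2|T_\tau|\lesssim\varphi^{-1}L_\varphi^3\,\m$. The sum includes tiles of all sides $b$.
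\end{lemma}

\begin{lemma}\label{persist}
For every $1$-node $v$, we have $|\xi_v|\lesssim\beta_{\tau(v)}$.
\end{lemma}

\begin{lemma}\label{onescale}
Let $\mathcal T$ be a collection of tiles with the same side $b$, and let $X\subseteq\R^2$. Then
\begin{equation}\label{crude}
\sum_{\tau\in\mathcal T}|T_\tau\cap X|\lesssim\A\,|X|^{1/p}|\mathcal T|^{1/q}.
\end{equation}
If $\varphi_\tau\le\varphi\lesssim1$ for all $\tau\in\mathcal T$, then
\begin{equation}\label{gain}
\sum_{\tau\in\mathcal T}|Y_\tau\cap X|\lesssim\big(\varphi^{2/q}\A+(\delta\varphi^2)^{-1/p}\big)|X|^{1/p}|\mathcal T|^{1/q}.
\end{equation}
\end{lemma}

The important feature of \eqref{gain} is the power $\varphi^{2/q}$ in place of $\varphi^{1/q}$. We first use these lemmas to prove \eqref{goal}.

\subsubsection{Estimates on Vertical Lines}

Let $\alpha$ be small, and put
\[
\alpha_0=\alpha^{(1-r)/2},\qquad\gamma=\eta=\alpha^{n},\qquad L=n'\log(1/\alpha).
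\]
Here $n\ge4$ is chosen so that $\gamma^{(1-2/q)/2}\le\alpha^3$, and $n'$ is large compared with $n$.

Let $E'=\{M_V\one_E>a_0\}$, where $a_0=a_0(p,K)$ is small. The weak $(1,1)$ inequality and its local form give $|E'|\lesssim|E|$ and $M_V\one_{E'}\lesssim M_V\one_E$. Call $R$ \emph{incident} at $x\in I_R$ if
\[
[\ell_R(x)-200b_R,\ell_R(x)+200b_R]\subseteq E'_x.
\]
Since $\av g_R\le K\lambda$, the cross-sections of $R$ in which $E$ has density at most $200a_0$ contribute at most $(200a_0)^{1-r}K\lambda\le\lambda/2$ to $\av{\one_E}_R$. So $R$ is incident on a set of measure at least $\lambda|I_R|/2$.

Fix $x$ and use $1$-nodes in the standard grid. The \emph{top} intervals are the maximal dyadic intervals in which $E'_x$ has density at least $\alpha$. The \emph{bottom} intervals are the maximal ones with density at least $\alpha_0$. If $J$ is a top interval, then $g(x,\cdot)\gtrsim\alpha^r$ on any fixed dilate of $J$. Since $\av g_R\le K\lambda$, the nodes over top intervals satisfy
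\begin{equation}\label{top}
\int\sum_{v\text{ top}}m_v\,dx\lesssim\alpha^{-r}\lambda\m.
\end{equation}

Call $R$ \emph{lost} at $x\in I_R$ if $\ell_R(x)$ lies in a top interval $J$ with $|J|\ge100b_R$, but $R$ is not alive at $(x,|J|)$.

\begin{claim}\label{lost}
Each $R$ is lost on a set of measure $\lesssim\eta\alpha^{-r}\lambda|I_R|$.
\end{claim}

\begin{proof}
First consider the $x$ for which $|J|>10^{-4}h_R$. The tube $T=T(\ell_R,2h_R,I_R)$ belongs to $\mathcal U_{\delta_1}$, and $z_R\in T^*$. So $\av g_T\le\eta\lambda$ by \eqref{onG}. Since $g\gtrsim\alpha^r$ on the cross-section of $T$ at each such $x$, these $x$ obey the bound.

For the other $x$ there is a tube $R'$ transverse to $R$, with $x\in I_{R'}\subseteq I_R$ and
\[
\theta=|s_R-s_{R'}|\le10|J|\le10^{-3}h_R.
\]
Transversality gives $d(\ell_R,\ell_{R'})\le10^4\theta$ and $b_R+b_{R'}<\theta/4$. Hence
\[
V_{R'}\subseteq\{x':\theta/2\le|u(x',\ell_R(x'))-s_R|\le2\theta\}\subseteq V(\ell_R,h_R)\setminus V_R.
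\]

The handle $H'$ of $R'$ lies in $I_R$. This is automatic for $G_U$. For $G_W$, if $H'\supsetneq I_R$, then the disjoint sets $V_R$ and $V_{R'}$ both have density at least $\delta/2$ in $I_R$. That contradicts the definition of $h_R$.

Group these $R'$ by the dyadic size of $\theta$, and take the maximal handles in each group. The annuli above have bounded overlap as the group varies, and $V_{R'}$ has density at least $\delta$ in $H'$. So these handles have total length $\lesssim(\delta_1-\delta_0)|I_R|/\delta$.

For each maximal handle, the tube $T'=T(\ell_{R'},b_{R'},H')$ belongs to $\mathcal U_\delta$, and $\av g_{T'}\le U_\delta g(z_{R'})$. If $x\in H'$ and $\ell_R(x)$ lies in a top interval of length $\gtrsim\theta$, then $g\gtrsim\alpha^r$ on the cross-section of $T'$ at $x$. Such $x$ have measure $\lesssim\alpha^{-r}U_\delta g(z_{R'})|H'|$. Sum over the handles and use \eqref{onG}.
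\end{proof}

Let $\mathcal J_x$ consist of the dyadic intervals that lie in a top interval but in no bottom interval. Let $\mathcal V_x$ consist of the top nodes and their descendants over intervals of $\mathcal J_x$. A tube born at a descendant of a top node is lost. So all such births have total mass, integrated in $x$, at most
\begin{equation}\label{born}
C\eta\alpha^{-r}\lambda\m.
\end{equation}
A tube that is incident and not lost at $x$ belongs to every node of a chain running from a top node to a node over a bottom interval.

Put $e(J)=\alpha+\av{E'_x}_J$, and define $\zeta_J$ so that $e$ takes the values $e(J)(1\pm\zeta_J)$ on the halves of $J$. Orthogonality, and the convexity of $e\log(e/\alpha)$, give respectively
\begin{equation}\label{Eside}
\sum_{J\in\mathcal J_x}\zeta_J^2|J|\lesssim\alpha^{-2}|E'_x|,\qquad\sum_{J\in\mathcal J_x}\zeta_J^2|E'_x\cap J|\lesssim L|E'_x|.
\end{equation}

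Call $R$ \emph{good} at $x$ if it is incident, it is not lost, and the nodes of its chain that belong to $\mathcal V_x$ satisfy
\begin{equation}\label{good}
\sum|\zeta_J\xi_v|\ge1,\qquad\sum_{f_v\ge\gamma}\xi_v^2<L.
\end{equation}

\begin{claim}
If $\alpha$ is small, then $\int\sum_{R\text{ good at }x}b_R\,dx\ge\lambda\m/4$.
\end{claim}

\begin{proof}
The incident tubes have integrated mass at least $\lambda\m/2$, and the lost ones are negligible by Claim \ref{lost}. It remains to bound the mass of the chains that violate \eqref{good}.

For the first condition, let $\Gamma_v$ be the sum of $|\zeta\xi|$ over the strict ancestors of $v$ in $\mathcal V_x$. We have
\[
\sum_\pm\tfrac12m_v(1\pm\xi_v)\,e(J)(1\pm\zeta_J)=m_ve(J)(1+\zeta_J\xi_v).
\]
So the sum of $m_ve(J)\exp(-\Gamma_v)$ does not increase when we pass from a node to its children, except by twice the mass born. Now $e\le3\alpha$ on top intervals and $e\ge\alpha_0$ on bottom intervals. By \eqref{top} and \eqref{born}, the bottom nodes with $\Gamma_v<1$ have integrated mass
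\[
\lesssim\alpha_0^{-1}(\alpha^{1-r}+\eta\alpha^{-r})\lambda\m\lesssim\alpha_0\lambda\m.
\]

For the second condition, let $\Gamma_v'$ be the sum of $\xi^2$ over the strict ancestors with $f\ge\gamma$, and stop when $\Gamma'_v\ge L$. By \eqref{concave}, for a small $c>0$ the sum of $|J|\psi_\gamma(f_v)\exp(c\Gamma'_v)$ does not increase, except by $O(\exp(cL))$ times the mass born. Since $\gamma^{1/2}f_v\lesssim\psi_\gamma(f_v)\le f_v$, the stopped nodes have integrated mass
\[
\lesssim\gamma^{-1/2}(\exp(-cL)+\eta)\alpha^{-r}\lambda\m\lesssim\alpha\lambda\m.\qedhere
\]
\end{proof}

Let $\nu_v\le m_v$ be the mass of the good tubes in $v$. On a good chain, the nodes with $f_v\ge\gamma$ and $|\xi_v|>2L|\zeta_J|$ contribute at most $1/2$ to the first sum in \eqref{good}. Therefore
\begin{equation}\label{three}
\lambda\m\lesssim\int\sum|\zeta_J\xi_v|\,\nu_v\,dx,
\end{equation}
where the sum is over the nodes of $\mathcal V_x$ in the following three cases. For dyadic $b$ and $t$, let $X_{b,t}$ be the union of the segments $\{x\}\times J$ with $J\in\mathcal J_x$, $|J|=b$ and $t<|\zeta_J|\le2t$.

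\medskip
\noindent CASE A: $f_v<\gamma$ and $|\xi_v|f_v>\gamma^{1/2}|\zeta_J|$. Summing \eqref{concave} over $\mathcal V_x$, and using \eqref{top} and \eqref{born}, gives
\[
\int\sum_{f_v<\gamma}\xi_v^2f_v^2|J|\,dx\lesssim\gamma\alpha^{-r}\lambda\m.
\]
So these nodes contribute $O(\gamma^{1/2}\alpha^{-r}\lambda\m)$. This can be absorbed into the left side of \eqref{three}.

\medskip
\noindent CASE B: $f_v<\gamma$ and $|\xi_v|f_v\le\gamma^{1/2}|\zeta_J|$. For dyadic $a$, let $\mathcal T_{b,a}$ be the tiles of side $b$ with $a<\beta_\tau\varphi_\tau\le2a$. Applying Lemma \ref{flat} at each dyadic $\varphi\lesssim1$ gives $\sum_{b,a}a^2|\mathcal T_{b,a}|\lesssim\m$.

Suppose $\{x\}\times J\subseteq X_{b,t}$ and $\tau(v)\in\mathcal T_{b,\rho t}$, with $\rho$ dyadic. By Lemma \ref{persist},
\[
|\zeta_J\xi_v|\nu_v\le|\zeta_J\xi_v|f_v|J|\lesssim t^2\min(\rho,\gamma^{1/2})|J|.
\]
By \eqref{crude}, H\"older's inequality in $(b,t)$, and \eqref{Eside}, the contribution of this case is
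\begin{align*}
&\lesssim\A\sum_\rho\min(\rho,\gamma^{1/2})\sum_{b,t}t^2|X_{b,t}|^{1/p}|\mathcal T_{b,\rho t}|^{1/q}\\
&\lesssim\A\sum_\rho\min(\rho,\gamma^{1/2})\,(\alpha^{-2}|E|)^{1/p}(\rho^{-2}\m)^{1/q}\ \lesssim\ \alpha\A|E|^{1/p}\m^{1/q}.
\end{align*}
The sum in $\rho$ converges because $q>2$.

\medskip
\noindent CASE C: $f_v\ge\gamma$ and $|\xi_v|\le2L|\zeta_J|$. Let $\mathcal T_{b,\beta,\varphi}$ be the tiles of side $b$ with $\beta<\beta_\tau\le2\beta$ and $\varphi/2<\varphi_\tau\le\varphi$. Only $O(L)$ dyadic values of $\varphi$ occur, since $\gamma\le\varphi\lesssim1$.

The cross-section of a good tube of $v$ lies in $E'_x$, and at least half of it lies in $J$. By the Vitali covering lemma and \eqref{packing},
\begin{equation}\label{nu}
\nu_v\lesssim|(Y_{\tau(v)}\cap E')_x\cap J|.
\end{equation}

Fix $X=X_{b,t}$ and $\mathcal T=\mathcal T_{b,\beta,\varphi}$. Let $\nu(X,\mathcal T)$ be the integral in $x$ of $\sum\nu_v$ over the nodes with $\{x\}\times J\subseteq X$ and $\tau(v)\in\mathcal T$. By \eqref{nu}, we can bound $\nu(X,\mathcal T)$ by applying \eqref{gain} to $E'\cap X$.

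There is also a second bound. For dyadic $a\le2\alpha_0$, let $X^a\subseteq X$ be the union of the segments in which $E'$ has density in $(a/2,a]$. By \eqref{nu} and \eqref{crude},
\[
\nu(X,\mathcal T)\lesssim\sum_aa\,\A|X^a|^{1/p}|\mathcal T|^{1/q}\lesssim\alpha_0^{1/q}\A|E'\cap X|^{1/p}|\mathcal T|^{1/q}.
\]
Since $\min(\varphi^2,\alpha_0)\le\varphi\alpha_0^{1/2}$, the two bounds together give
\[
\nu(X,\mathcal T)\lesssim\mathbf H\,|E'\cap X|^{1/p}(\varphi|\mathcal T|)^{1/q},\qquad\mathbf H=\alpha_0^{1/(2q)}\A+C_\alpha\delta^{-1/p}.
\]

Write $\beta=\rho t$. By Lemma \ref{persist}, $|\zeta_J\xi_v|\lesssim t^2\min(\rho,L)$. By H\"older's inequality, \eqref{Eside} and Lemma \ref{flat}, the contribution of this case is
\begin{align*}
&\lesssim\mathbf H\sum_{\varphi,\rho}\min(\rho,L)\sum_{b,t}t^2|E'\cap X_{b,t}|^{1/p}(\varphi|\mathcal T_{b,\rho t,\varphi}|)^{1/q}\\
&\lesssim\mathbf H\sum_{\varphi,\rho}\min(\rho,L)\,(L|E|)^{1/p}(\rho^{-2}L^3\m)^{1/q}\ \lesssim\ L^3\mathbf H|E|^{1/p}\m^{1/q}.
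\end{align*}

\medskip
Combining the cases, \eqref{three} becomes
\[
\lambda\m^{1/p}\lesssim\big(L^3\alpha_0^{1/(2q)}A_W(\delta)^{1/p}+C_\alpha\big)\delta^{-1/p}|E|^{1/p}.
\]
As $\alpha\to0$, the factor $L^3\alpha_0^{1/(2q)}$ tends to $0$. This proves \eqref{goal}, and hence the covering lemma, once the three lemmas are established.

\subsubsection{Proofs of the Three Lemmas}

\begin{proof}[Proof of Lemma \ref{flat}]
We may assume $\varphi\lesssim1$. Put $m(x)=\sum_{R:\,x\in I_R}b_R$, so that $\int m=\m$. The node $v(\tau,x)$ has density at least $\varphi_\tau/256$, and each node arises from $O(1)$ tiles. By \eqref{Z}, it is enough to show that the $256$-nodes at $x$ in a fixed grid satisfy
\begin{equation}\label{disc}
\sum_{v:\,f_v\ge\varphi}D_v^2|J|\lesssim\varphi^{-1}L_\varphi^3\,m(x).
\end{equation}
We may ignore all nodes above some arbitrarily large scale.

Let $\chi_v$ be the mass that dies at $v$ plus the mass born at its children. Sum \eqref{concave} over all nodes, and over dyadic multiples $\gamma$ of $\varphi$ with $\varphi\le\gamma\lesssim1$. Since each tube is born and dies once, we get
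\begin{equation}\label{energy}
\sum_v\big(\xi_v^2m_v\min(1,f_v/\varphi)+\chi_v\big)\lesssim L_\varphi\,m(x).
\end{equation}

Fix $v=(J,\sigma)$ with $f_v\ge\varphi$, and $y\in J$. Let $v_0=v,v_1,\dots$ be the descendants whose intervals $J_n$ contain $y$. Consider the mass of $\mu_{v_n}$ to the left of $y$, minus the corresponding mass for the uniform density $f_{v_n}$ on $J_n$. When we pass from $n$ to $n+1$, this difference changes by $O(|\xi_{v_n}|m_{v_n}+\chi_{v_n})$. It is $0$ once the chain has ended.

Either $\sum_n\chi_{v_n}\ge m_v$, or $m_{v_n}\le2m_v$ for all $n$. Since $D_v\le1$, we conclude that
\[
D_v\lesssim\sum_{n\ge0}\max_{v'}\Big(|\xi_{v'}|\min\Big(1,\frac{m_{v'}}{m_v}\Big)+\min\Big(1,\frac{\chi_{v'}}{m_v}\Big)\Big),
\]
where $v'$ runs over the descendants of $v$ of generation $n$.

Put $\omega_n=\min(1,2^{-n}/\varphi)$. We have $m_{v'}/m_v\le2^{-n}f_{v'}/\varphi$, $f_{v'}\lesssim1$ and $\chi_{v'}\lesssim2^{-n}|J|$. So $|J|$ times the square of the $n$th term is
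\[
\lesssim\varphi^{-1}\omega_n\sum_{v'}\big(\xi_{v'}^2m_{v'}\min(1,f_{v'}/\varphi)+\chi_{v'}\big).
\]
Each $v'$ has at most one $n$th ancestor, and $\sum_n\omega_n^{1/2}\lesssim L_\varphi$. Minkowski's inequality and \eqref{energy} now give \eqref{disc}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{persist}]
Let $v=(J,\sigma)$ be a $1$-node at $x_0$, and let $\tau=\tau(v)=(Q,I)$. We may assume that $\beta=\beta_\tau$ is less than a small constant. By \eqref{Z} and Chebyshev's inequality, there are $x_1,x_2\in Z_\tau$ with $|x_1-x_2|\ge|I|/16$ and $D_{v(\tau,x_i)}\le2\beta$. Let $f_i$ be the density of $v(\tau,x_i)$. The point of the proof is that uniform distribution at these two abscissas forces it at $x_0$.

Define
\[
\tilde s(c)=\min_{R\in S_\tau}\big(s_R+4b_R+10^{-4}|c-c_R|\big),\qquad\Phi_x(c)=c+\tilde s(c)x.
\]
Each $\Phi_x$ is increasing and bi-Lipschitz. By parallelism, $|\Phi_x(c_R)-\ell_R(x)|\le4b_R$ for $R\in S_\tau$. On $K'=[c_Q-10b,c_Q+10b]$ we have $|\tilde s-s_Q|\le b$. So $\Phi_x(K')$ lies within $11b$ of $\ell_Q(x)$, and $\Phi_{x_0}(K')\supseteq J$.

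Let $\mu_x$ be the measure with a mass $b_R$ at $\ell_R(x)$ for each $R\in S_\tau$. Then $\mu_0$ places these masses at the points $c_R$. Fix $c\in K'$ and $x\in I$. Suppose a tube is counted in exactly one of $\mu_0((-\infty,c])$ and $\mu_x((-\infty,\Phi_x(c)])$. Then $|\ell_R(x)-\Phi_x(c)|\le4b_R$. Such a tube belongs to both nodes $v(\tau,x_i)$, so $b_R\lesssim\beta f_ib$ by the bound on their discrepancies. By \eqref{packing}, all such tubes have total mass $O(\beta f_ib)$.

Hence for every interval $K''\subseteq K'$ and $i=1,2$,
\[
\mu_{x_0}(\Phi_{x_0}K'')=\mu_{x_i}(\Phi_{x_i}K'')+O(\beta f_ib)=f_i|\Phi_{x_i}K''|+O(\beta f_ib).
\]
Since $\Phi_x$ is affine in $x$, we have $|\Phi_{x_0}K''|=a_1|\Phi_{x_1}K''|+a_2|\Phi_{x_2}K''|$ with $|a_i|\le16$. Therefore
\[
|\Phi_{x_0}K''|=\Big(\frac{a_1}{f_1}+\frac{a_2}{f_2}\Big)\mu_{x_0}(\Phi_{x_0}K'')+O(\beta b).
\]
Choose $K''$ so that $\Phi_{x_0}K''$ is either half of $J$. The two halves then have masses in the ratio $1+O(\beta)$. Since $\mu_v$ is the restriction of $\mu_{x_0}$ to $J$, the lemma follows.
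\end{proof}

\begin{proof}[Proof of Lemma \ref{onescale}]
For fixed $Q$ the sets $Z(Q,I)$ are disjoint. By \eqref{Z}, the intervals of the tiles $(Q,I')$ with $I'\subseteq I$ have total length at most $4|I|$. Say that $(Q,I)\in\mathcal T$ has generation $j$ if $I$ is strictly contained in exactly $j$ intervals $I'$ with $(Q,I')\in\mathcal T$. The tubes of generation $j$ then have total measure $O(2^{-cj})$ times that of generation $0$.

Within one generation the sets $T_\tau^*$ have bounded overlap, because $z\in T_\tau^*$ implies $d(\ell_z,\ell_Q)\lesssim b$. Also $|T_\tau^*|\ge\delta|T_\tau|/2$. Applying the analogue of \eqref{dual} to each generation proves \eqref{crude}. The same argument applies to the vertical dilates $4T_\tau$, and it also shows that, for any set $\Omega'$,
\begin{equation}\label{pack2}
\sum_{\tau\in\mathcal T:\,T_\tau\subseteq\Omega'}|T_\tau|\lesssim|\Omega'|/\delta.
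\end{equation}
In particular $\|\sum_{\mathcal T'}\one_{4T_\tau}\|_{q,\infty}^q\lesssim\A^q|\mathcal T'|$ for every $\mathcal T'\subseteq\mathcal T$.

For \eqref{gain} it suffices to prove
\begin{equation}\label{weak}
k^q\Big|\Big\{\sum_{\mathcal T}\one_{Y_\tau}>k\Big\}\Big|\lesssim\big(\varphi^2\A^q+(\delta\varphi^2)^{1-q}\big)|\mathcal T|.
\end{equation}
If $k\le C/(\delta\varphi^2)$, this is Chebyshev's inequality. Assume that $k$ is larger.

Say that $\tau'$ \emph{follows} $\tau$ if $I'\subseteq I$, $T_\tau\cap T_{\tau'}\ne\emptyset$, and $|s_Q-s_{Q'}||I'|\le10b$. Then $T_{\tau'}\subseteq4T_\tau$. Let $\mathcal T'$ be the tiles that follow at least $k/100$ tiles of $\mathcal T$. By \eqref{pack2},
\[
|\mathcal T'|\lesssim|\mathcal T|/(\delta k)\lesssim\varphi^2|\mathcal T|.
\]
So the set where $\sum_{\mathcal T'}\one_{Y_\tau}>k/2$ satisfies \eqref{weak}.

Let $F$ be the set where the remaining tiles contribute more than $k/2$, and let $X=\{\sum_{\mathcal T}\one_{4T_\tau}\ge k/10\}$. Fix $z=(x_0,y_0)\in F$. Divide the remaining tiles with $z\in Y_\tau$ into a shorter half and a longer half. Take $\tau=(Q,I)$ in the shorter half. Order the longer half by the difference between their slopes and $s_Q$, and take $\tau'$ in the upper half of this ordering. Put $\theta=|s_Q-s_{Q'}|$.

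The lower half of the ordering has at least $k/10$ members, so $\tau$ does not follow all of them. Hence $\theta|I|>10b$. The parallelogram
\[
\Pi=\{(x,y)\in T_\tau:|x-x_0|\le b/\theta\}
\]
therefore has measure $\gtrsim b^2/\theta$. It lies in $4T_{\tau'}$, and in $4T_{\tau''}$ for every $\tau''$ in the lower half. Thus $\Pi\subseteq X$.

On the other hand, the slopes of the tubes in $Y_\tau$ differ from those in $Y_{\tau'}$ by at least $\theta/2$. Summing the areas of their intersections gives
\[
|Y_\tau\cap Y_{\tau'}|\lesssim\frac{(\varphi b)^2}{\theta}\lesssim\varphi^2|X\cap4T_\tau\cap4T_{\tau'}|.
\]
Every $z\in F$ lies in $Y_\tau\cap Y_{\tau'}$ for $\gtrsim k^2$ pairs with this property. Since $q>2$,
\[
k^2|F|\lesssim\varphi^2\int_X\Big(\sum_{\mathcal T}\one_{4T_\tau}\Big)^2\lesssim\varphi^2k^{2-q}\A^q|\mathcal T|.
\]
This proves \eqref{weak}.
\end{proof}

\end{document}
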